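\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prob}[thm]{Problem}
\newtheorem{dfn}[thm]{Definition}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\gS}{\mathfrak{S}}
\newcommand{\rK}{\mathrm{K}}
\newcommand{\sm}{\mathsf{m}}
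\newcommand{\sk}{\mathsf{k}}
\newcommand{\Rc}{\check{R}}
\newcommand{\Exp}{\mathrm{Exp}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\Ind}{\mathrm{Ind}}
\newcommand{\Tor}{\mathcal{T}\!or}
\newcommand{\ch}{\mathrm{ch}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\la}{\lambda}
\newcommand{\La}{\Lambda}

\begin{document}

\begin{center}
{\Large $\rK$-Theoretic $R$-Matrices for the Hilbert Schemes\\[1mm]
of Points on an Arbitrary Surface}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\bigskip

\begin{abstract}
\noindent
For every smooth quasi-projective complex surface $S$ we construct a trigonometric $R$-matrix acting on the algebraic $\rK$-theory of $\bigsqcup_{m,n}S^{[m]}\times S^{[n]}$, and we prove that it is unitary and satisfies the Yang-Baxter equation. It is a correspondence with integer coefficients, given by a closed formula in which the spectral parameter enters through a single tautological class. The canonical bundle takes the place of the quantum parameter. For $S=\A^2$ one recovers the Fock space $R$-matrix of the quantum toroidal algebra of type $\mathfrak{gl}_1$. The proof combines an exchange relation of vertex operators on the plane with a theorem which carries identities between \'etale local correspondences from the plane to all surfaces. For projective $S$ we also obtain commuting transfer matrices on $\rK(S^{[n]})$ and a rational $R$-matrix with values in Chow groups.
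\end{abstract}

\section{Introduction}

This paper concerns the Yang-Baxter equation for the Hilbert schemes $S^{[n]}$ of points on a smooth surface $S$. Maulik and Okounkov \cite{MO} attached $R$-matrices to Nakajima quiver varieties by means of stable envelopes. Their construction was extended to $\rK$-theory in \cite{Ok,OS} and to elliptic cohomology in \cite{AO}. For the Jordan quiver it gives an operator on the product of two Hilbert schemes of the plane.

Much of the representation theory of Hilbert schemes is not special to the plane. For a general surface, the cohomology of $\bigsqcup_nS^{[n]}$ carries actions of Heisenberg algebras \cite{Na,Gr}, Virasoro algebras \cite{Le}, deformed $W_{1+\infty}$-algebras \cite{MMSV} and affine Yangians \cite{Pf,LS}. In $\rK$-theory, Negu\c{t} constructed actions of the elliptic Hall algebra and of deformed $W$-algebras on moduli spaces of sheaves on surfaces \cite{Ne1,Ne2}. The geometric construction of the $R$-matrix does not extend in the same way. It uses the symplectic variety of framed sheaves of rank two, and a general surface has no such moduli space. This leaves the following problem.

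\begin{prob}\label{prob}
Let $S$ be a smooth surface with canonical bundle $\omega$. Construct a solution of the Yang-Baxter equation for the Hilbert schemes of $S$ which extends the one for $\A^2$, and whose vacuum matrix element is the ratio of the Euler classes of the tautological bundles $\cO^{[n]}$ and $\omega^{[n]}$.
\end{prob}

\noindent
Two cases are known.
\begin{itemize}
\item[1)] {\it The plane.} In cohomology the $R$-matrix is the reflection operator of a Virasoro algebra \cite{MO}. In $\rK$-theory its role is played by the intertwiner of two Fock modules of the quantum toroidal algebra of type $\mathfrak{gl}_1$ \cite{FHMZ,GN}. Garbali and Negu\c{t} \cite{GN} expressed this intertwiner through the eigenvalues of a Macdonald operator, and discussed its relation to stable envelopes. Tensor products of these operators act on the localized equivariant theory of a toric surface.
\item[2)] {\it Cohomology of a general surface.} Arbesfeld \cite{Ar} used a Virasoro algebra to construct a solution on the tensor square of $\bigoplus_n\mathrm{H}^*(S^{[n]})$.
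\end{itemize}
To our knowledge the problem has remained open in $\rK$-theory for a general surface. Algebraic $\rK$-theory has no K\"unneth formula and may have torsion. So one cannot work in the tensor square of a Fock space, and the equation has to be proved for correspondences.

We solve Problem \ref{prob} in algebraic $\rK$-theory, over $\Z$, for every smooth quasi-projective surface. Let $L$ be a line bundle on $S$ and $u$ a variable, and write $\wedge_uV=\sum_ku^k\wedge^kV$. Our solution, in braid form, is
\begin{align}
\Rc(uL)&=\cE\begin{pmatrix}1&0&\omega\\0&1&-1\end{pmatrix}\circ
\bigl(1\boxtimes1\boxtimes\sm(uL)\bigr)\circ
\cE\begin{pmatrix}1&0\\0&1\\-1&1\end{pmatrix},\label{R}\\
\sm(uL)&=\frac{\wedge_{-u}L^{[n]}}{\wedge_{-u}(L\otimes\omega)^{[n]}}\qquad\text{on }S^{[n]}.\label{m}
\end{align}
The correspondences $\cE(g)$ are built from restriction and induction for symmetric groups through the McKay correspondence. The right factor in \eqref{R} moves some points from two Hilbert schemes to a third one. The middle factor multiplies by \eqref{m} on the third one, and the left factor returns the points. Theorem \ref{main} states that $\Rc$ is unitary, satisfies the Yang-Baxter equation and has the required vacuum matrix element.

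For the plane, \eqref{R} is a variant of the formula of \cite{GN}, and we claim no novelty there. The passage to other surfaces rests on Theorem \ref{transfer}. It says that the $\rK$-class of an \'etale local, multiplicative correspondence is determined on every surface by its character on $\A^2$. Universality arguments of this kind go back to Ellingsrud, G\"ottsche and Lehn \cite{EGL}, who treated characteristic numbers; see also \cite{LQ}. Our axioms are modelled on the factorizable sheaves of \cite[Sec.5.3]{Ok} and the universal factorization algebras of \cite{Cl}. A related calculus of kernels for the plane appears in \cite{Me}. We prove the version which we need from the beginning.

The plan is the following. In Sec.\ref{sec:hilb} we define the $R$-matrix and state the main theorem. Sec.\ref{sec:plane} treats the plane by vertex operators. In Sec.\ref{sec:local} we introduce local sheaves and prove the reduction to the plane. In Sec.\ref{sec:general} we prove the main theorem, and then derive an intertwining relation, commuting transfer matrices and the rational limit.

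\section{Hilbert Schemes and the $R$-Matrix}\label{sec:hilb}

We fix the language of correspondences and give a precise meaning to \eqref{R}.

Let $S$ be a smooth quasi-projective surface over $\C$, not necessarily connected. Let $G$ be a torus acting on $S$, possibly trivial. All sheaves are $G$-equivariant, and $\rK(X)$ is the Grothendieck group of equivariant coherent sheaves on $X$. We use $\Z/2$-graded sheaves with the Koszul sign rule. The class of such a sheaf is its even part minus its odd part, and $\Pi$ denotes the change of parity.

\subsection{The McKay correspondence}

Let $S^{(n)}=S^n/\gS_n$, and let $\cZ_n$ be the reduced fibre product of $S^{[n]}$ and $S^n$ over $S^{(n)}$. For a line bundle $L$, the tautological bundle $L^{[n]}$ has the fibre $\mathrm{H}^0(\xi,L|_\xi)$ at $\xi\in S^{[n]}$.

\begin{thm}\cite{Ha1,Ha2,BKR}\label{BKR}
The map $\cZ_n\to S^{[n]}$ is finite and flat of degree $n!$. Let $\cP$ be the direct image of $\cO_{\cZ_n}$, and regard the vector bundles $\cP$ and $\cP^\vee$ as $\cO_{\cZ_n}$-modules. Then $\cP$ is the Fourier-Mukai kernel of an equivalence
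\[
\Phi:D^b(S^{[n]})\to D^b_{\gS_n}(S^n),
\]
and $\cP^\vee$ is the inverse kernel.
\end{thm}

A {\it coloured set} with $r$ colours is a finite set $I$ with a map $c:I\to\{1,\dots,r\}$. Bijections of coloured sets preserve colours, and $\Aut(I)$ is the group of such bijections of $I$. If $I$ has $n_c$ elements of colour $c$, then $\Phi$ identifies
\[
\rK(S^{[n_1]}\times\cdots\times S^{[n_r]})\cong\rK_{\Aut(I)}(S^I).
\]

\subsection{Kernels}

For coloured sets $I,J$, let $Z_{I,J}\subset S^I\times S^J$ be the locus where the zero-cycles $\sum_{i\in I}x_i$ and $\sum_{j\in J}y_j$ are equal. It is finite over each of the two factors.

\begin{dfn}
A kernel from $r$ colours to $r'$ colours is a collection of $\Z/2$-graded coherent sheaves $\cK_{I,J}$ on $S^I\times S^J$, supported on $Z_{I,J}$ and functorial for bijections of $I$ and $J$. Here $I$ has $r'$ colours and $J$ has $r$ colours. The class $[\cK]$ is the collection of the classes of these sheaves in $\rK_{\Aut(I)\times\Aut(J)}(Z_{I,J})$.
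\end{dfn}

We also allow a further grading by $\N^2$ with coherent pieces. It is recorded by variables $u,v$, so that $[\cK]$ is a power series in them. The composition of kernels is
\begin{equation}\label{conv}
(\cK\circ\cK')_{I,I'}=\bigoplus_J\bigoplus_k\Pi^k\Bigl(\mathrm{pr}_*\Tor_k(\cK_{I,J},\cK'_{J,I'})\Bigr)^{\Aut(J)}.
\end{equation}
Here $J$ runs over isomorphism classes of coloured sets, the sheaves are pulled back to $S^I\times S^J\times S^{I'}$, and $\mathrm{pr}$ forgets $S^J$. On classes, \eqref{conv} is the usual convolution. Theorem \ref{BKR} turns the class of a kernel into correspondences between products of Hilbert schemes, supported on their fibre products over $S^{(n)}$, and this respects composition. The external product $\cK\boxtimes\cK'$ lets $\cK$ and $\cK'$ act on disjoint sets of colours.

We need two kinds of kernels. First, let $g=(g_{cd})$ be an $r'\times r$ matrix whose entries are $\Z/2$-graded sums of powers of $\omega$. We write $1$ for $\cO$ and $-1$ for $\Pi\cO$. Set
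\[
\cE(g)_{I,J}=\bigoplus_{\varphi:J\to I}\gamma_{\varphi*}\Bigl(\mathop{\boxtimes}_{j\in J}g_{c(\varphi(j)),c(j)}\Bigr).
\]
In this sum $\varphi$ runs over all bijections of the underlying sets, and $\gamma_\varphi:S^J\to S^I\times S^J$ is the graph $x_{\varphi(j)}=y_j$. The unit matrix gives the identity kernel $\mathbf{1}$.

Secondly, let $E$ be a $\Z/2$-graded vector bundle on $\bigsqcup_nS^{[n]}$. For sets $I,J$ with $n$ elements and one colour, let $\cZ_I,\cP_I$ be the copies of $\cZ_n,\cP$ with points labelled by $I$. Set
\[
\cM(E)_{I,J}=\bigoplus_k\Pi^kR^k\pi_*(E\otimes\cP_I\otimes\cP_J^\vee),\qquad
\pi:\cZ_I\times_{S^{[n]}}\cZ_J\to S^I\times S^J.
\]
By Theorem \ref{BKR}, the class of $\cM(E)$ corresponds to multiplication by $E$ on the Hilbert scheme.

\subsection{The $R$-matrix}

We expand all rational functions at $u=v=0$. The class \eqref{m} is represented by the graded symmetric algebra
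\begin{equation}\label{m1}
\Sym\bigl(u\,\Pi L^{[n]}\oplus u\,(L\otimes\omega)^{[n]}\bigr).
\end{equation}
With $V=(L^{-1})^{[n]}$ and $V'=(L^{-1}\otimes\omega)^{[n]}$, the class $\sm(u^{-1}L^{-1})$ is represented by
\begin{equation}\label{m2}
\det V\otimes(\det V')^{-1}\otimes\Sym\bigl(u\,\Pi V^\vee\oplus u\,V'^\vee\bigr).
\end{equation}

\begin{dfn}
The kernel $\Rc(uL)$ on two colours is the composition \eqref{R}, in which $\sm(uL)$ stands for $\cM(E)$ with $E$ given by \eqref{m1}. The kernel $\Rc(u^{-1}L^{-1})$ is defined in the same way from \eqref{m2}. On $r$ colours, $\Rc_i$ acts as $\Rc$ on the colours $i,i+1$ and as $\mathbf{1}$ on the others.
\end{dfn}

\begin{thm}\label{main}
Let $S$ be a smooth quasi-projective surface and let $L,L'$ be line bundles on it. The classes of the above kernels have the following properties.
\begin{itemize}
\item[(1)] They satisfy the Yang-Baxter equation
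\[
\Rc_1(vL')\,\Rc_2(uvLL')\,\Rc_1(uL)=\Rc_2(uL)\,\Rc_1(uvLL')\,\Rc_2(vL').
\]
\item[(2)] $\Rc(uL)$ and $\Rc(u^{-1}L^{-1})$ are inverse to each other.
\item[(3)] The block of $\Rc(uL)$ from $S^{[0]}\times S^{[n]}$ to $S^{[n]}\times S^{[0]}$ is multiplication by
\begin{equation}\label{vac}
\frac{\mathsf{e}(uL^{[n]})}{\mathsf{e}(u(L\otimes\omega)^{[n]})},\qquad\mathsf{e}(V)=\wedge_{-1}V^\vee.
\end{equation}
\item[(4)] If $G$ is trivial, each block of $\Rc(uL)$ is a polynomial in $u$ and $(1-u)^{-1}$.
\end{itemize}
\end{thm}

\noindent
{\it Example.}\ With one point in total, $\Rc$ acts on $\rK(S)\oplus\rK(S)$ by
\[
\begin{pmatrix}1&0\\0&1\end{pmatrix}+\frac{1-uL}{1-uL\omega}\begin{pmatrix}-\omega&\omega\\1&-1\end{pmatrix}.
\]
This is the middle block of the six-vertex matrix, with $\omega$ as the quantum parameter.

\section{Vertex Operators and Exchange Relations on the Plane}\label{sec:plane}

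In this section $S=\A^2$. We show that \eqref{R} intertwines the currents of the deformed $W$-algebra, and deduce the Yang-Baxter equation for characters.

\subsection{Characters and symbols}

Let $q,t$ be the torus weights of the two coordinate functions, and set
\[
\hbar=qt,\qquad M=(1-q)(1-t).
\]
Then $\omega$ has weight $\hbar$. The weights of $L,L'$ occur only together with $u,v$, and we absorb them into these variables. We use plethystic notation, with $\Exp[A]=\exp\sum_{n>0}p_n[A]/n$. Let $F_r$ be the ring of symmetric functions over $\Q(q,t)$ in $r$ alphabets $X=(X_1,\dots,X_r)$. For an operator $O$ on $F_r$, set
\[
\sk_O[X,Y]=O\,\Exp[X\cdot Y/M],\qquad\sigma_O[X,Y]=\Exp[-X\cdot Y/M]\,\sk_O[X,Y],
\]
where $O$ acts on $X$ and $X\cdot Y=\sum_cX_cY_c$. We call $\sigma_O$ the symbol of $O$. The series $\sk_O$ is defined in the same way for $O:F_r\to F_{r'}$.

For a kernel $\cK$, let $\ch\,\cK[X,Y]$ be the sum of the Frobenius characters of the spaces of sections of the $\cK_{I,J}$. We attach to $\cK$ the operator $O$ with $\sk_O=\ch\,\cK$. This respects composition. Indeed, by taking equivariant free resolutions one sees that the alternating trace on the $\Tor_k$ in \eqref{conv} is the product of the traces on the two factors, divided by the trace on $\C[(\A^2)^J]$. For a permutation of cycle type $\mu$, the last trace is $1/p_\mu[M]$. So \eqref{conv} becomes contraction with the scalar product whose reproducing kernel is $\Exp[X\cdot Y/M]$.

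For vectors $\alpha,\beta\in\Z[\hbar^{\pm1}]^r$, define the vertex operator
\[
V_{\alpha,\beta}(z)f=\Exp[-z\,\alpha\cdot X]\,f[X+\beta M/z].
\]
The normal product is ${:}V_{\alpha,\beta}(z)V_{\alpha',\beta'}(z){:}=V_{\alpha+\alpha',\beta+\beta'}(z)$. It applies to shifted arguments as well, since $V_{\alpha,\beta}(z/\hbar)=V_{\alpha/\hbar,\hbar\beta}(z)$. For $V=V_{\alpha,\beta}(z)$, the definitions give
\begin{equation}\label{symb}
\begin{aligned}
\sigma_V&=\Exp[-z\,\alpha\cdot X+\beta\cdot Y/z],\\
\sigma_{VO}&=\sigma_V\,\sigma_O[X+\beta M/z,Y],\qquad
\sigma_{OV}=\sigma_V\,\sigma_O[X,Y-\alpha Mz].
\end{aligned}
\end{equation}

For $r=1$, write $D(z)=V_{1,1}(z)=\sum_kD_kz^k$. For a box $\square=(i,j)$ of a partition, put $\chi_\square=q^{j-1}t^{i-1}$, and let $B_\la=\sum_{\square\in\la}\chi_\square$. The modified Macdonald polynomials $\tilde H_\la$ form a basis of $F_1$, and we use three known facts about them.
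\begin{itemize}
\item[(M1)] At the fixed point $\la$, the fibre of $\cP$ has character $\tilde H_\la$ and the fibre of $\cO^{[n]}$ has character $B_\la$ \cite{Ha1}.
\item[(M2)] $D_0\tilde H_\la=(1-MB_\la)\tilde H_\la$ \cite{GHT}.
\item[(M3)] If $\la=\nu\cup\square$, the coefficient of $\tilde H_\la$ in $p_1\tilde H_\nu$ is non-zero \cite[VI.6]{Mac}.
\end{itemize}
By (M1), the class \eqref{m} acts as
\[
\sm(u)\tilde H_\la=\prod_{\square\in\la}\frac{1-u\chi_\square}{1-u\hbar\chi_\square}\,\tilde H_\la.
\]
Write $\sk=\sk_{\sm(u)}$. By the Cauchy identity, $\cE(g)$ has character $\Exp[\sum_{c,d}X_cg_{cd}Y_d/M]$, so it is the substitution $X_d\mapsto\sum_cX_cg_{cd}$. Hence \eqref{R} becomes
\begin{equation}\label{Rsymb}
\sigma_{\Rc_i(u)}=\sk[\hbar X_i-X_{i+1},\,Y_{i+1}-Y_i].
\end{equation}

\subsection{An integral formula}

\begin{prop}\label{key}
For alphabets $A,B$ one has
\begin{align}
&\Exp[B/z]\,\sk[A-M/z,B]+u\,\Exp[-zA/\hbar]\,\sk[A+\hbar M/z,B]\nonumber\\
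&\qquad=\Exp[-zA/\hbar]\,\sk[A,B+Mz/\hbar]+u\,\Exp[B/z]\,\sk[A,B-Mz].\label{star}
\end{align}
\end{prop}

\noindent
{\it Proof.}\ We represent $\sm(u)$ by integrals of vertex operators, as is done for Macdonald operators in \cite{FHHSY,GN}. The coefficients in \eqref{star} are rational in $q,t$, so we may take algebraically independent complex numbers with $|q|,|t|<1$. Set
\[
\zeta(x)=\frac{(1-x)(1-\hbar x)}{(1-qx)(1-tx)},\qquad\kappa=\frac{1-\hbar}{M},\qquad e(z)=\Exp[-zA+B/z].
\]
The Taylor series of $\zeta(x)$ is $\Exp[-Mx]$, and $\zeta(x)=\zeta(1/(\hbar x))$. Consider
\[
\phi[A,B]=\sum_{n\ge0}\frac{(\kappa u)^n}{n!}\oint_{|z_i|=1}\prod_{i=1}^n\frac{dz_i}{2\pi\sqrt{-1}\,z_i}\ \prod_{i\ne j}\zeta(z_i/z_j)\prod_{i=1}^ne(z_i).
\]
Each term has equal degrees in $A$ and $B$. So $\phi$ is the symbol of a degree preserving operator $O$ on $F_1$, whose coefficients are power series in $u$.

Let $\psi(z)=\prod_i\zeta(z_i/z)^{-1}$. Its expansions at $z=\infty$ and $z=0$ are
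\[
\psi_\infty=\Exp\Bigl[M\sum_iz_i/z\Bigr],\qquad\psi_0=\Exp\Bigl[M\sum_iz/(\hbar z_i)\Bigr].
\]
Inserting them in the integrand gives $\phi[A-M/z,B]$ and $\phi[A,B+Mz/\hbar]$, respectively. For distinct $z_i$, the function $\psi$ has simple poles at $z_i$ and $\hbar z_i$. With $\delta(x)=\sum_{k\in\Z}x^k$, its partial fraction expansion yields
\[
\psi_\infty-\psi_0=\frac1\kappa\sum_{i=1}^n\Bigl(\delta(z_i/z)\prod_{j\ne i}\zeta(z_j/z_i)^{-1}-\delta(\hbar z_i/z)\prod_{j\ne i}\zeta(z_i/z_j)^{-1}\Bigr).
\]
Insert this in the integrand, reduce to $i=n$ by symmetry, and integrate over $z_n$. The first term leaves $e(z)\prod_{j<n}\zeta(z/z_j)$, with the product expanded in $z$. The second leaves $e(z/\hbar)\prod_{j<n}\zeta(\hbar z_j/z)$, with the product expanded in $1/z$. Therefore
\begin{align}
&\phi[A-M/z,B]-\phi[A,B+Mz/\hbar]\nonumber\\
&\qquad=u\,e(z)\,\phi[A,B-Mz]-u\,e(z/\hbar)\,\phi[A+\hbar M/z,B].\label{star2}
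\end{align}

It remains to identify $O$. By \eqref{symb}, the right side of \eqref{star2} is the symbol of $u(OD(z)-D(z/\hbar)O)$. The coefficient of $z^0$ gives $[O,D_0]=0$. The eigenvalues in (M2) are distinct, so $O\tilde H_\la=O_\la\tilde H_\la$ for some series $O_\la$. The symbol of $[O,p_1]$ is $M\,\partial\phi/\partial p_1[B]$, so the coefficient of $z^1$ gives
\[
O\,(p_1+u\hbar D_1)=(p_1+uD_1)\,O.
\]
From $D(z)p_1=(p_1+M/z)D(z)$ we get $MD_1=[D_0,p_1]$. Thus for $\la=\nu\cup\square$, the matrix element of $D_1$ from $\nu$ to $\la$ is $-\chi_\square$ times that of $p_1$. By (M3),
\[
(1-u\hbar\chi_\square)\,O_\la=(1-u\chi_\square)\,O_\nu.
\]
Hence $O=O_\emptyset\,\sm(u)$, where $O_\emptyset$ has constant term $1$. Substituting $\phi=O_\emptyset\,\Exp[-AB/M]\,\sk$ in \eqref{star2}, we obtain \eqref{star}.
\qed

\subsection{Exchange relations}

Let $\epsilon_1,\dots,\epsilon_r$ be the standard basis vectors and let $\mathbf{u}=(u_1,\dots,u_r)$ be variables. For $1\le i,k\le r$, set
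\begin{align*}
\La_i(z)&=V_{\alpha_i,\epsilon_i}(z),\qquad\alpha_i=\epsilon_i+(1-\hbar^{-1})\sum_{j>i}\epsilon_j,\\
W_k(z|\mathbf{u})&=\sum_{i_1<\dots<i_k}u_{i_1}\cdots u_{i_k}\,{:}\La_{i_1}(z)\La_{i_2}(z/\hbar)\cdots\La_{i_k}(z/\hbar^{k-1}){:}\,.
\end{align*}
Up to a change of oscillators, these are the currents of the deformed $W$-algebra \cite{AKOS,FF}, in the form in which they act on a tensor product of $r$ Fock modules of the quantum toroidal algebra \cite{FHSSY}. Let $s_i$ exchange $u_i$ and $u_{i+1}$.

\begin{prop}\label{exch}
For all $i$ and $k$,
\[
\Rc_i(u_{i+1}/u_i)\,W_k(z|\mathbf{u})=W_k(z|s_i\mathbf{u})\,\Rc_i(u_{i+1}/u_i).
\]
\end{prop}

\noindent
{\it Proof.}\ Put $a=\hbar\epsilon_i-\epsilon_{i+1}$, $b=\epsilon_{i+1}-\epsilon_i$, $A=a\cdot X$ and $B=b\cdot Y$. We have
\[
a\cdot\epsilon_i=\hbar,\quad a\cdot\epsilon_{i+1}=-1,\quad b\cdot\alpha_i=-\hbar^{-1},\quad b\cdot\alpha_{i+1}=1,\quad\alpha_i-\alpha_{i+1}=a/\hbar.
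\]
With $C=\Exp[-z\,\alpha_{i+1}\cdot X+Y_i/z]$, the symbols of $\La_i$ and $\La_{i+1}$ are $C\,\Exp[-zA/\hbar]$ and $C\,\Exp[B/z]$. By \eqref{symb} and \eqref{Rsymb}, the identity \eqref{star} multiplied by $C$ says that
\begin{equation}\label{basic}
\bigl(u\La_i(z)+\La_{i+1}(z)\bigr)\Rc_i(u)=\Rc_i(u)\bigl(\La_i(z)+u\La_{i+1}(z)\bigr).
\end{equation}

Call $V_{\alpha,\beta}$ neutral if $a\cdot\beta=b\cdot\alpha=0$. By \eqref{symb}, a neutral operator commutes with $\Rc_i$, and \eqref{basic} remains true if $\La_i,\La_{i+1}$ are replaced by their normal products with the same neutral operator. The operators $\La_j$ with $j\ne i,i+1$ are neutral, and so is ${:}\La_i(z)\La_{i+1}(z/\hbar){:}$. Hence the terms of $W_k$ which contain both or neither of the indices $i,i+1$ commute with $\Rc_i$. The other terms come in pairs, and \eqref{basic} applies to each pair.
\qed

\subsection{The Yang-Baxter equation}

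\begin{lem}\label{cyclic}
Over $\Q(q,t,u_1,\dots,u_r)$, the vector $1$ generates $F_r$ under the coefficients of the $W_k(z|\mathbf{u})$.
\end{lem}

\noindent
{\it Proof.}\ In the power sum basis, the matrix elements of these coefficients are Laurent polynomials in $q,t$. Since $F_r$ is finite dimensional in each degree, it is enough to prove the statement at $q=t=1$. There $W_k$ is multiplication by
\[
e_k\bigl(u_1\Exp[-zX_1],\dots,u_r\Exp[-zX_r]\bigr),
\]
where $e_k$ is the elementary symmetric polynomial. For $n>0$, the coefficient of $z^n$ equals
\[
-\frac1n\sum_iu_i\frac{\partial e_k(\mathbf{u})}{\partial u_i}\,p_n[X_i]
\]
modulo products of power sums of lower degree. The matrix $(u_i\,\partial e_k/\partial u_i)$ is invertible. So these coefficients generate the ring of symmetric functions.
\qed

\begin{thm}\label{plane}
The operator $\Rc_i(u_{i+1}/u_i)$ is the only one which fixes $1$ and satisfies the relations of Proposition \ref{exch}. Moreover,
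\[
\Rc_1(v)\Rc_2(uv)\Rc_1(u)=\Rc_2(u)\Rc_1(uv)\Rc_2(v),\qquad\Rc(u)\Rc(u^{-1})=1.
\]
\end{thm}

\noindent
{\it Proof.}\ By \eqref{Rsymb}, $\Rc_i$ fixes $1$. By Lemma \ref{cyclic}, for each permutation $w$ there is at most one operator which fixes $1$ and intertwines all $W_k(z|\mathbf{u})$ with $W_k(z|w\mathbf{u})$. Put $u=u_2/u_1$ and $v=u_3/u_2$. Both sides of the first equation are such operators for the reversal of $(u_1,u_2,u_3)$. Both $\Rc(u^{-1})\Rc(u)$ and $1$ are such operators for the trivial permutation.
\qed

\section{Local Sheaves}\label{sec:local}

We now show that identities of characters on the plane imply identities of classes on every surface.

\subsection{Definition}

A {\it family} is a smooth morphism $\cS\to B$ of relative dimension two between smooth quasi-projective varieties, together with two line bundles $L,L'$ on $\cS$. A surface is a family over a point. A {\it morphism} $f$ from $\cS'\to B'$ to $\cS\to B$ is a commutative square for which $\cS'\to\cS\times_BB'$ is \'etale, together with isomorphisms between the pull-backs of the line bundles of $\cS$ and those of $\cS'$.

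For a finite set $N$, let $\cS^N$ be the fibre power over $B$. Let $U_f\subset\cS'^N$ consist of the tuples $(x_i)$ such that $f(x_i)=f(x_j)$ implies $x_i=x_j$. This set is open, because the diagonal of an \'etale map is open. Let $H$ be a finite group acting on $N$.

\begin{dfn}
A local sheaf $\cF$ on $(N,H)$ assigns to each family an $H$-equivariant coherent sheaf $\cF_\cS$ on $\cS^N$, and to each morphism $f$ an equivariant isomorphism $(f^N)^*\cF_\cS\cong\cF_{\cS'}$ over $U_f$. These isomorphisms are required to be compatible with composition.
\end{dfn}

Suppose that a linear algebraic group $G$ acts on $(S,L,L')$. The action and the projection are morphisms from the family $G\times S\to G$ to $S$, and they make $\cF_S$ a $G$-equivariant sheaf. In this section $G$ need not be a torus.

A {\it chart} is a morphism from an open subset of a family to the surface $\A^2$ with trivial line bundles. Any finite set of points in a fibre of $\cS\to B$ lies in an affine open set on which $L,L'$ are trivial. By choosing two functions with suitable $1$-jets, one finds a chart $g$ which sends these points to any prescribed distinct points of $\A^2$. The map $g^N$ is smooth. Hence every local sheaf is locally a smooth pull-back of $\cF_{\A^2}$. This has two consequences.
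\begin{itemize}
\item[(L1)] A construction whose base change maps are isomorphisms for charts has this property for all morphisms $f$, over $U_f$. Indeed, if $x\in U_f$ and $g$ is a chart with $f(x)\in U_g$, then $g\circ f$ is a chart with $x\in U_{g\circ f}$. In particular, kernels, cokernels, images and $\Tor$ sheaves of local sheaves are local.
\item[(L2)] For a partition $P$ of the set $N$, let $\Delta_P:\cS^P\to\cS^N$ be the partial diagonal. Let $\cS^P_\circ\subset\cS^P$ be the locus of distinct points. Any two points of the strata $\cS^P_\circ$, in any two families, are sent by charts to the same point of $(\A^2)^N$. So the support of a local sheaf is a union $\Delta_\Sigma$ of partial diagonals, for a set $\Sigma$ of partitions which does not depend on the family.
\end{itemize}
We always take $\Sigma$ to be $H$-stable and closed under coarsening.

\subsection{Reduction to diagonals}

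Let $\Gamma=GL_2\times\C^\times\times\C^\times$. It acts on $\A^2$ and its two trivial line bundles. Each family carries a $\Gamma$-torsor, which consists of frames of the relative tangent bundle and of $L,L'$. For a partition $P$, let $H_P\subset H$ be its stabilizer, and put $\Gamma_P=\Gamma^P\rtimes H_P$. A finite dimensional representation $V$ of $\Gamma_P$ has an associated $H_P$-equivariant vector bundle $V_\cS$ on $\cS^P$. It gives the local sheaf
\[
\cD(P,V)_\cS=\Ind_{H_P}^H\,\Delta_{P*}V_\cS.
\]

\begin{prop}\label{devissage}
Let $\cF$ be a local sheaf supported on $\Delta_\Sigma$. There are virtual representations $V_P$ of $\Gamma_P$, one for each $H$-orbit in $\Sigma$, such that
\[
[\cF_S]=\sum_P[\cD(P,V_P)_S]\qquad\text{in }\rK_{G\times H}(\Delta_\Sigma)
\]
for every surface $S$ and every linear algebraic group $G$ acting on $(S,L,L')$.
\end{prop}

\noindent
{\it Proof.}\ We use induction on the size of $\Sigma$. Choose $P\in\Sigma$ with the largest number of blocks, and let $\Sigma'$ be the complement of its orbit. Then $\cS^P_\circ$ is open in $\Delta_\Sigma$. By (L1) and the induction hypothesis, we may work modulo local sheaves supported on $\Delta_{\Sigma'}$.

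{\it Step 1.} Let $\cJ$ be the ideal of the reduced union of the diagonals $\Delta_{hP}$, $h\in H$. For large $k$, the sheaf $\cJ^k\cF$ is supported on $\Delta_{\Sigma'}$. An exponent which works for $\A^2$ works for all families, by means of charts. Passing to the quotients $\cJ^i\cF/\cJ^{i+1}\cF$, we may assume $\cJ\cF=0$. Put $\cG=\Delta_P^*\cF$, which is a local sheaf on $(P,H_P)$. The natural map
\[
\cF\to\Ind_{H_P}^H\,\Delta_{P*}\cG
\]
is an isomorphism off $\Delta_{\Sigma'}$. So it is enough to treat $\cG$, modulo local sheaves which vanish on $\cS^P_\circ$.

{\it Step 2.} Let $\cS\times P$ be the disjoint union of copies of $\cS$ indexed by the blocks $b\in P$. The part of $(\cS\times P)^P$ on which the $b$-th point lies in the $b$-th copy is isomorphic to $\cS^P$. Let $\widetilde\cG_\cS$ be the restriction of $\cG_{\cS\times P}$ to this part. We let $H_P$ act on the points and on the copies at the same time. Then $\widetilde\cG$ is a local sheaf on $(P,H_P)$.

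The sheaf $\widetilde\cG$ is locally free. For $\A^2$ this holds because translations of the separate copies act transitively on $(\A^2)^P$, and for other families it follows by charts.

The morphism $\cS\times P\to\cS$ gives an equivariant isomorphism $\cG\cong\widetilde\cG$ over $\cS^P_\circ$. Let $j:\cS^P_\circ\to\cS^P$ be the inclusion, and let $\cG'$ be the sum of the images of $\cG$ and $\widetilde\cG$ in $j_*j^*\cG$. This sheaf is coherent. It is local by (L1), since $j_*$ commutes with flat base change. The maps $\cG\to\cG'$ and $\widetilde\cG\to\cG'$ are isomorphisms over $\cS^P_\circ$. Hence we may replace $\cG$ by $\widetilde\cG$.

{\it Step 3.} Let $V$ be the fibre of $\widetilde\cG_{\A^2}$ at the origin. It is a representation of $\Gamma_P$, because $\Gamma^P$ acts on $\A^2\times P$. We claim that
\begin{equation}\label{assoc}
[\widetilde\cG_S]=[V_S]\qquad\text{in }\rK_{G\times H_P}(S^P).
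\end{equation}
Let $\cN\to S\times\A^1$ be the deformation to the normal cone of the diagonal of $S\times S$, mapped to $S$ by the first projection. Pull back $L,L'$ to $\cN$ by the second projection. We get a family with a section. Over $S\times\{1\}$ it is $S\times S$ with the diagonal section. Over $S\times\{0\}$ it is the tangent bundle with the zero section, and there the line bundles are pulled back from the base. The latter family is the one associated with the $\Gamma$-torsor of $S$ and the $\Gamma$-surface $\A^2$.

Over the base $S^P\times\A^1$, form the disjoint union of the pull-backs of $\cN$ along the projections indexed by $b\in P$. Their sections give a section of the $P$-th fibre power of this family. The pull-back of $\cG$ along it is a $G\times H_P$-equivariant vector bundle on $S^P\times\A^1$. Its restriction at $1$ is $\widetilde\cG_S$, and its restriction at $0$ is $V_S$. Homotopy invariance of equivariant $\rK$-theory \cite{Th} gives \eqref{assoc}. Applying $\Ind_{H_P}^H\Delta_{P*}$ completes the induction.
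\qed

\medskip
The $V_P$ can be detected on copies of the plane. For a partition $P$ of $N$, consider the component of $(\A^2\times P)^N$ on which each point $x_i$ lies in the copy labelled by the block of $i$. The group $\Gamma_P$ preserves this component, with $H_P$ acting both on $N$ and on the copies. Let $\ch_P\cF$ be the character of $\Gamma_P$ on the sections of $\cF_{\A^2\times P}$ over it. This is a well defined series: the simultaneous dilation of the copies grades these sections, with finite dimensional pieces and degrees bounded below.

\begin{thm}\label{vanish}
Let $\cF$ be a $\Z/2$-graded local sheaf supported on $\Delta_\Sigma$. If $\ch_P\cF=0$ for all $P$, then $[\cF_S]=0$ in $\rK_{G\times H}(\Delta_\Sigma)$ for all $S$ and $G$.
\end{thm}

\noindent
{\it Proof.}\ Apply Proposition \ref{devissage} to the even and odd parts, and take the difference. Suppose that some $V_P$ is non-zero, and choose such a $P$ with the largest number of blocks. Use the proposition for the surface $\A^2\times P$ and the group $\Gamma^P\rtimes\gS_P$. The component which defines $\ch_P$ meets $\Delta_Q$ only if $Q$ refines $P$. By the choice of $P$, only $Q=P$ contributes. Hence $\ch_P\cF$ is the character of $V_P\otimes\C[(\A^2)^P]$. Its term of lowest degree is that of $V_P$, which is non-zero. This contradiction shows that all $V_P$ vanish.
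\qed

\subsection{Multiplicative kernels}

\begin{dfn}
A multiplicative kernel is a kernel $\cK$, given for all families, with the following properties.
\begin{itemize}
\item[(1)] Each graded piece of $\cK_{I,J}$ is a local sheaf on $(I\sqcup J,\Aut(I)\times\Aut(J))$.
\item[(2)] Let $S=\bigsqcup_{d\in D}S_d$ be a finite disjoint union of surfaces. On the part of $S^I\times S^J$ given by decompositions $I=\bigsqcup_dI_d$ and $J=\bigsqcup_dJ_d$, there is a graded isomorphism
\[
(\cK_{I,J})_S\cong\mathop{\boxtimes}_{d\in D}(\cK_{I_d,J_d})_{S_d}.
\]
It is natural for bijections of $I,J,D$ and for isomorphisms of the $S_d$ with their line bundles.
\end{itemize}
\end{dfn}

\begin{lem}\label{mult}
The kernels $\cE(g)$, and the kernels $\cM(E)$ with $E$ as in \eqref{m1} or \eqref{m2}, are multiplicative. External products and compositions of multiplicative kernels are multiplicative.
\end{lem}

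\noindent
{\it Proof.}\ For $\cE(g)$ and for external products this follows at once from the definitions, with $\omega$ the relative canonical bundle.

For $\cM(E)$ we use relative Hilbert schemes. Suppose that an \'etale map is injective on the support of a zero-cycle. Then it identifies the finite subschemes supported there, and their deformations, with their images. So over $U_g$, for a chart $g$, the scheme $\cZ_I\times_{\cS^{[n]}}\cZ_J$ and the sheaves $\cP_I$, $\cP_J^\vee$, $E$ are pulled back from the plane. Here we use that smooth pull-back preserves reducedness. Flat base change and (L1) give property (1).

On a disjoint union, the components of the Hilbert scheme and of $\cZ_I$ are products, and the tautological bundles are direct sums. The functor $\Sym$ turns sums into tensor products. So does the ratio of the two determinants in \eqref{m2}, where the signs for permuting summands cancel because $V$ and $V'$ have equal rank. The K\"unneth formula gives property (2). Its signs are accounted for by the parity $\Pi^k$ of $R^k\pi_*$.

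Now consider the composition \eqref{conv}. The $\Tor$ sheaves are local by (L1). They are supported on the locus $Z$ where $\sum_ix_i=\sum_jy_j$, and $Z$ is finite over $\cS^{I\sqcup I'}$. Let $f$ be a morphism and take a point of $U_f\subset\cS'^{I\sqcup I'}$ with $I$-coordinates $x_i'$. Every tuple $y$ with $\sum_jy_j=\sum_if(x_i')$ has a unique lift $y'$ with $\sum_jy'_j=\sum_ix'_i$. Thus the \'etale map from the open set $U_f\subset\cS'^{I\sqcup J\sqcup I'}$ to the base change of $\cS^{I\sqcup J\sqcup I'}$ is bijective over $Z$. It is therefore an isomorphism over each infinitesimal neighbourhood of $Z$. Finite direct images and invariants of finite groups commute with base change, so property (1) holds.

For property (2), decompose $S^J$ according to the maps $J\to D$. Taking $\Aut(J)$-invariants and summing over $J$ gives a sum over isomorphism classes of tuples $(J_d)$, with invariants under $\prod_d\Aut(J_d)$. The K\"unneth formula for $\Tor$ then gives the required isomorphism.
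\qed

\begin{thm}\label{transfer}
If two multiplicative kernels have the same character on $\A^2$, then they have the same class on every smooth quasi-projective surface.
\end{thm}

\noindent
{\it Proof.}\ Let $\cK$ be multiplicative and let $P$ be a partition of $I\sqcup J$. For a block $b$, let $E_b$ be the space of sections of $\cK_{I\cap b,J\cap b}$ on the plane. It is a representation of $\Gamma\times\Aut(I\cap b)\times\Aut(J\cap b)$. Its character is determined by the restriction to the maximal torus of $\Gamma$ times the finite groups, hence by $\ch\,\cK$.

By property (2), $\ch_P\cK_{I,J}$ is the supertrace on $\bigotimes_{b\in P}E_b$. An element $h\in\Gamma_P$ permutes the factors according to the Koszul rule. Its supertrace is a product over the cycles of $h$ on $P$. A cycle of length $l$ through $b$ contributes the supertrace of $h^l$ on $E_b$, with the grading variables raised to the $l$-th power. So $\ch\,\cK$ determines all $\ch_P\cK_{I,J}$.

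If $\ch\,\cK=\ch\,\cK'$, we can therefore apply Theorem \ref{vanish} to the coefficient of each monomial in $u,v$ of $\cK_{I,J}\oplus\Pi\cK'_{I,J}$.
\qed

\section{The Yang-Baxter Equation for a General Surface}\label{sec:general}

We prove Theorem \ref{main} and draw three consequences.

\subsection{Proof of the main theorem}

By Lemma \ref{mult}, both sides of (1) are multiplicative kernels. So are the two products of $\Rc(uL)$ and $\Rc(u^{-1}L^{-1})$, and the identity kernel. On the plane, the required equalities of characters are the expansions at $u=v=0$ of the identities in Theorem \ref{plane}. Theorem \ref{transfer} now gives (1) and (2).

For (3), note from the two matrices in \eqref{R} that a point can pass from colour $2$ to colour $1$ only through colour $3$. So the block in question is $\cE(\omega)\circ\sm(uL)$. The kernel $\cE(\omega)$ is multiplication by $\omega^{\boxtimes n}$. This bundle descends to $S^{(n)}$, and its pull-back to $S^{[n]}$ is $\det(L\otimes\omega)^{[n]}\otimes(\det L^{[n]})^{-1}$ \cite{EGL}. For a bundle $V$ of rank $n$ we have
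\[
\mathsf{e}(uV)=(-u)^{-n}(\det V)^{-1}\wedge_{-u}V,
\]
and \eqref{vac} follows.

For (4), let $G$ be trivial. The polynomial $\wedge_{-u}(L\otimes\omega)^{[n]}-(1-u)^n$ has coefficients of rank zero, and these are nilpotent. Hence $\sm(uL)$ lies in $\rK(S^{[n]})[u,(1-u)^{-1}]$. The other two factors of \eqref{R} do not depend on $u$.
\qed

\medskip
\noindent
{\it Remark.}\ By Theorems \ref{plane} and \ref{transfer}, the solution is unique in the following sense. Any multiplicative kernel whose character on the plane is the normalized intertwiner has the class $[\Rc]$ on every surface.

\subsection{Intertwining relation}

The vertex operators make sense on $S$ when one adds a marked point $x_o$. Let $\alpha=(\alpha^1,\alpha^2)$ and $\beta=(\beta^1,\beta^2)$ be pairs of $\Z/2$-graded sums of powers of $\omega$. For sets $I,J$ with two colours, define a sheaf on $S^I\times S^J\times S$ by
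\[
\cV(\alpha,\beta)_{I,J}=\bigoplus_{I'\subset I,\ J'\subset J}\mathbf{1}_{I\setminus I',\,J\setminus J'}\boxtimes
\Delta_*\Bigl(\bigotimes_{i\in I'}\Pi\alpha^{c(i)}\otimes\bigotimes_{j\in J'}\beta^{c(j)}\Bigr),
\]
where $\Delta:S\to S^{I'}\times S^{J'}\times S$ is the small diagonal. This correspondence removes and creates points at $x_o$. Formula \eqref{conv} defines its composition with a kernel on either side. Put
\[
\La_1=\cV\bigl((\cO,\cO\oplus\Pi\omega^{-1}),(\cO,0)\bigr),\qquad\La_2=\cV\bigl((0,\cO),(0,\cO)\bigr),
\]
and let $L_o$ be the pull-back of $L$ from the marked point.

\begin{prop}
On every surface one has the equality of classes
\[
(uL_o\La_1+\La_2)\circ\Rc(uL)=\Rc(uL)\circ(\La_1+uL_o\La_2).
\]
\end{prop}

\noindent
{\it Proof.}\ The argument for compositions in Lemma \ref{mult} needs the support condition for only one of the two factors. So both sides are local sheaves on $I\sqcup J\sqcup\{o\}$. On a disjoint union, each side is the external product of the same expression on the surface containing $x_o$ and of $\Rc(uL)$ on the other surfaces. As in the proof of Theorem \ref{transfer}, all characters $\ch_P$ are thus determined by the characters on the plane. There $\cV(\alpha,\beta)$ has character $M^{-1}\sk_{V_{\alpha,\beta}(z)}$, if $z$ records $|I|-|J|$. The two sides have the same character by \eqref{basic}, and Theorem \ref{vanish} applies.
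\qed

\subsection{Transfer matrices}

Let $S$ be projective. Let $R$ be $\Rc$ followed by the exchange of the two factors. Theorem \ref{main} (1) takes the form
\begin{equation}\label{YBE}
R_{23}(vL')R_{13}(uvLL')R_{12}(uL)=R_{12}(uL)R_{13}(uvLL')R_{23}(vL').
\end{equation}
Take the block of $R$ from $S^{[k]}\times S^{[n]}$ to itself, pull it back to the diagonal of the two factors $S^{[k]}$, and push it forward along $S^{[k]}$. Denote the result by $\tr_kR$, and set
\[
T(uL)=\sum_{k\ge0}y^k\,\tr_kR(uL)\ \in\ \rK(S^{[n]}\times S^{[n]})[[u,y]].
\]

\begin{cor}
The coefficients in $u$ of the series $T(uL)$, for all line bundles $L$, commute with one another. At $y=0$, the series $T(uL)$ is multiplication by \eqref{vac}.
\end{cor}

\noindent
{\it Proof.}\ By Theorem \ref{main} (2) and \eqref{YBE}, the products $R_{23}R_{13}$ and $R_{13}R_{23}$ are conjugate by $R_{12}(uL)$. This operator preserves the total number $k$ of points in the first two factors. The partial trace over these factors is invariant under such a conjugation, by the projection formula. Summing the partial traces with weights $y^k$, we get
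\[
T(vL')\,T(uvLL')=T(uvLL')\,T(vL').
\]
Since $L,L'$ are arbitrary, the first statement follows. The second is Theorem \ref{main} (3).
\qed

\subsection{The rational limit}

Let $S$ be projective and $G$ trivial.

\begin{cor}\label{chow}
There are Chow correspondences $\check r(s,L)$ on $\bigsqcup_{m,n}S^{[m]}\times S^{[n]}$, with coefficients in $\Q[s^{-1}]$, such that
\[
\check r_1(s',L')\,\check r_2(s+s',LL')\,\check r_1(s,L)=\check r_2(s,L)\,\check r_1(s+s',LL')\,\check r_2(s',L').
\]
Their block from $S^{[0]}\times S^{[n]}$ to $S^{[n]}\times S^{[0]}$ is multiplication by
\begin{equation}\label{chern}
\frac{\sum_ks^{-k}c_k(L^{[n]})}{\sum_ks^{-k}c_k((L\otimes\omega)^{[n]})}.
\end{equation}
\end{cor}

\noindent
{\it Proof.}\ Fix the total number $n$ of points, so that all products of Hilbert schemes which occur have dimension $2n$. Send a $\rK$-theoretic correspondence to its Chern character times the Todd class of the source, and multiply the component of codimension $2n+d$ by $\varepsilon^d$. By the Grothendieck-Riemann-Roch theorem, this map respects compositions and external products. By Theorem \ref{main} (4), we may substitute $u=e^{\varepsilon s}$ and $v=e^{\varepsilon s'}$ in the Yang-Baxter equation.

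The correspondences $\cE(g)$ are supported on fibre products over $S^{(n)}$. These have dimension at most $2n$, since the Hilbert-Chow morphism is semismall. So the images of the $\cE(g)$ contain no negative powers of $\varepsilon$. Let $\xi_i$ and $\eta_i$ be the Chern roots of the two tautological bundles in \eqref{m}. The image of $\sm(uL)$ is multiplication by
\[
\prod_i\frac{1-e^{\varepsilon(s+\xi_i)}}{1-e^{\varepsilon(s+\eta_i)}}=\prod_i\frac{s+\xi_i}{s+\eta_i}+O(\varepsilon).
\]
Hence the image of $\Rc$ is regular at $\varepsilon=0$, and we define $\check r$ to be its value there. The equation and \eqref{chern} are the limits of Theorem \ref{main} (1) and (3).
\qed

\medskip
\noindent
{\it Remark.}\ We expect that $\check r(s,\cO)$ induces in cohomology the operator of \cite{Ar}, up to conventions. We have not proved this, and nothing above depends on it.

\end{document}
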